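\documentclass[journal]{IEEEtran}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[noadjust]{cite}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle#1|}
\allowdisplaybreaks

\begin{document}
\title{On the additivity of two-way capacities:\\
Dephasing activates the relative entropy bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider quantum communication over qubit Pauli channels when classical communication is free in both directions. If such a channel $\cP$ makes an error with probability $0<p<\frac12$, then its two-way capacity satisfies $Q_2(\cP)\le 1-h(p)$, and this bound is known to be strict whenever all three Pauli errors occur. We show that the bound is attained once $\cP$ is used alongside a qubit dephasing channel $\cZ$ with a suitable noise level:
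$\lim_{k\to\infty}[Q_2(\cP\otimes\cZ^{\otimes k})-kQ_2(\cZ)]=1-h(p)$,
and the convergence is exponentially fast. It follows that $Q_2(\cP\otimes\cZ)>Q_2(\cP)+Q_2(\cZ)$ for every such channel in which all three errors occur, and in particular for the depolarizing channel. Thus the two-way quantum capacity and the distillable entanglement are neither additive nor convex, and additivity already fails for two Bell-diagonal states of two qubits. We also prove that, if one of the three errors is absent, then a single use of a three-qubit dephasing channel suffices to attain the bound exactly.
\end{abstract}

\section{Introduction}
Entanglement distillation, introduced by Bennett \emph{et al.}~\cite{BBPSSW,BDSW}, turns many copies of a noisy state $\omega$, shared by Alice and Bob, into a smaller number of maximally entangled qubit pairs (ebits). The parties may use local operations and two-way classical communication (LOCC). The largest number of ebits per copy that they can obtain, with error tending to zero, is the distillable entanglement $D(\omega)$. The corresponding quantity for a channel $\mathcal N$ is the two-way quantum capacity $Q_2(\mathcal N)$. It is the largest number of qubits per channel use that can be sent reliably when LOCC is free.

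For Pauli noise both quantities can be described in terms of binary strings. Let $\ket\Phi=(\ket{00}+\ket{11})/\sqrt2$. For $e=(x,z)\in\F^2$, let
\begin{equation*}
P_e=X^xZ^z,\quad \ket{B_e}=(I\otimes P_e)\ket\Phi,\quad B_e=\proj{B_e}.
\end{equation*}
For $N$ pairs and $s\in\F^{2N}$, we write $P_s$, $\ket{B_s}$ and $B_s$ for the tensor products, and we call $s$ the \emph{label}. A Pauli channel $\mathcal N$ applies $P_s$ for a random $s$. Its Choi state is the Bell-diagonal state $\omega=\sum_s\PP(s)B_s$.
\begin{remark}\label{rem}
One use of a Pauli channel produces its Choi state, and teleportation through the Choi state reproduces the channel. Hence $Q_2(\mathcal N)=D(\omega)$~\cite{BDSW}. A tensor product of Pauli channels is again a Pauli channel, so our results can be read either for channels or for states. In the proofs we regard $\omega$ as a pure state $\ket{B_s}$ whose label is random and unknown.
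\end{remark}
Throughout, $\cP$ denotes a one-qubit Pauli channel with Choi state
\begin{equation*}
\rho=(1-p)B_0+p\sum_{e\ne0}v_eB_e,\qquad 0<p<\tfrac12,
\end{equation*}
where $v$ is a probability distribution on the three errors. E.g., the uniform $v$ gives the depolarizing channel. The dephasing channel $\cZ_q$ applies $Z$ with probability $q$, and its Choi state is $\sigma_q=(1-q)B_{(0,0)}+qB_{(0,1)}$.

Logarithms are in base $2$. We write $H$ for the Shannon entropy, $h$ for the binary entropy function, and $C(x)=1-h(x)$. For a Bell-diagonal state $\omega$ of $N$ pairs and any separable state $\tau$, we have
\begin{equation}\label{general}
N-H(s)\le D(\omega)\le S(\omega\|\tau).
\end{equation}
The left side is the hashing rate~\cite{BDSW}. The right side, a quantum relative entropy, is the relative entropy bound~\cite{VP,Rains}, whose channel version is due to Pirandola \emph{et al.}~\cite{PLOB}. Each state $(B_0+B_e)/2$ with $e\neq 0$ is separable. Taking
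\begin{equation}\label{tau}
\tau_v=\sum_{e\ne0}v_e\frac{B_0+B_e}{2}
\end{equation}
gives $S(\rho\|\tau_v)=C(p)$, and therefore
\begin{equation}\label{gap}
C(p)-pH(v)\le Q_2(\cP)\le C(p).
\end{equation}
In particular $Q_2(\cZ_q)=C(q)$ for $0<q<\frac12$.

A line of adaptive protocols~\cite{VV,HDD,AJSS,BPlook} has narrowed the gap in \eqref{gap}, but it remains wide. For the depolarizing channel with $p=\frac14$, the protocol of \cite{BPlook} yields about $0.088$ ebits per use, whereas $C(\frac14)=0.18872\ldots$ (see \cite{BP}). Barber and Pirandola recently showed that the upper bound cannot be reached in general.
\begin{theorem}[{\cite[Theorem 1]{BP}}]\label{BPthm}
If $0<p<\frac12$ and $v_e>0$ for all three errors, then $D(\rho)<C(p)$.
\end{theorem}
They prove this for all operations that completely preserve the positivity of the partial transpose (PPT operations), a class that contains LOCC.

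Our subject is the behavior of $D$ and $Q_2$ when two resources are available at once. Distilling them separately shows that $D(\rho\otimes\sigma)\ge D(\rho)+D(\sigma)$, and the additivity problem asks whether equality always holds. Shor, Smolin and Terhal~\cite{SST} showed that additivity and convexity both fail \emph{if} a certain Werner state with non-positive partial transpose is undistillable. Their argument relies on bound entanglement, which does not exist for two qubits~\cite{HHH}. The capacity without classical assistance is known to be non-additive~\cite{SY}, but that result does not apply to $Q_2$. We know of no earlier violation for $D$ with states of two qubits, or for $Q_2$ with qubit channels.

In this paper we give such a violation, using the depolarizing and the dephasing channel. We obtain it by determining exactly what a Pauli channel adds to a large supply of suitably dephased pairs. The answer is the upper bound in \eqref{gap}. Section~\ref{main} contains the statements. In Section~\ref{proofs} we first construct a noisy test for the presence of an error and analyze the resulting posterior process, and then derive the theorems from it. The appendix proves one auxiliary lemma.

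\section{Main Results}\label{main}
For $0<q<\frac12$, define
\begin{equation*}
\theta=\Big(\frac{q}{1-q}\Big)^2,\qquad \zeta=1-4q(1-q)(1-2q)^2.
\end{equation*}
Both numbers lie in $(0,1)$. We say that $q$ is \emph{matched} to $p$ if $\frac{p}{1-p}=\theta^j$ for some integer $j\ge1$. Every $p\in(0,\frac12)$ has one matched $q$ for each $j$. Set $\Delta=0$ if $q$ is matched to $p$, and $\Delta=4(1-2q)^2$ otherwise.
\begin{theorem}\label{thm1}
Let $\cP$ be a qubit Pauli channel with error probability $0<p<\frac12$. For $0<q<\frac12$ and $k\ge1$, let
\begin{equation*}
G_k=Q_2(\cP\otimes\cZ_q^{\otimes k})-kQ_2(\cZ_q).
\end{equation*}
Then
\begin{equation*}
C(p)-\Delta-\zeta^{\lfloor k/4\rfloor}\le G_k\le C(p).
\end{equation*}
In particular, if $q$ is matched to $p$, then
\begin{equation*}
\lim_{k\to\infty}G_k=1-h(p).
\end{equation*}
\end{theorem}
{\em Discussion:} The term $pH(v)$ in \eqref{gap} is what hashing pays to find out \emph{which} error has occurred. Our protocol avoids this cost. It collects noisy evidence about \emph{whether} a pair has an error, without learning anything about the type of the error. If the posterior probability of an error reaches $\frac12$, then the pair is in the separable state \eqref{tau} and is discarded. Otherwise this probability tends to zero and the pair is kept.

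The difficulty is that the condition $e=0$ is quadratic in the label, while the checks available in hashing are linear. The dephased pairs supply the missing nonlinearity. Four of them, conditioned on an odd number of phase flips, form a noisy version of a multiplication triple in the sense of Beaver~\cite{Bea91}. After the test their errors are affine functions of $e$, so local gates can remove these errors even though $e$ is still unknown. Besides Beaver's idea, we use the partial breeding technique of \cite{VV,HDD} and a stopping rule of the kind introduced by Wald~\cite{Wald}. The rule of sacrificing a pair when a check has equally likely outcomes appears in \cite{HDD}.

Theorems~\ref{BPthm} and~\ref{thm1} together answer the additivity question.
\begin{corollary}\label{cor}
Let $0<p<\frac12$, and suppose that $v_e>0$ for all three errors. The following hold for every $q$ matched to $p$, and for every $q<\frac12$ sufficiently close to $\frac12$.
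\begin{enumerate}
\item We have
\begin{align*}
Q_2(\cP\otimes\cZ_q)&>Q_2(\cP)+Q_2(\cZ_q),\\
D(\rho\otimes\sigma_q)&>D(\rho)+D(\sigma_q).
\end{align*}
\item Let $\mathcal M$ be the channel that applies $\cP$ or $\cZ_q$, each with probability $\frac12$, and tells Bob which one it applied. Let $\omega$ be its Choi state. Then
\begin{equation*}
Q_2(\mathcal M)\ge D(\omega)>\tfrac12D(\rho)+\tfrac12D(\sigma_q).
\end{equation*}
Hence neither $D$ nor $Q_2$ is convex.
\end{enumerate}
\end{corollary}
As an example, take the depolarizing channel with $p=\frac14$, and the matched value $q=(\sqrt3-1)/2$. Then $\zeta=91-52\sqrt3<0.9334$, and Theorem~\ref{thm1} gives $G_{600}>0.18868$. The computer-certified converse of \cite{BP} gives $Q_2(\cP)<0.18865$. This margin is small, since it is measured against a converse that holds for all PPT operations. We do not determine $Q_2(\cP)$ itself, and the true violation may be much larger.

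Theorem~\ref{thm1} also restricts the search for better converses. Suppose that an upper bound on $Q_2$ is subadditive under tensor products and is exact for dephasing channels. Then it is at least $C(p)$ for every channel $\cP$.

When one error is absent, the limit in Theorem~\ref{thm1} is not needed. Let $\lambda=\frac{1-2p}{1-p}$. Let $r$ be a uniform bit, let $a_r$ be a Bernoulli($\lambda$) variable independent of $r$, and set $a_{1-r}=0$. Denote by $\cY$ the three-qubit dephasing channel that applies $Z^r\otimes Z^{a_0}\otimes Z^{a_1}$.
\begin{theorem}\label{thm2}
Let $0<p<\frac12$, and suppose that $v_f=0$ for some error $f$. Then $Q_2(\cY)=2-h(\lambda)$, and
\begin{equation*}
Q_2(\cP\otimes\cY)=Q_2(\cY)+1-h(p).
\end{equation*}
\end{theorem}
{\em Discussion:} This is an exact two-way capacity for a four-qubit Pauli channel. It exceeds the hashing rate by $pH(v)$, which is positive when both remaining errors occur. It is shown in \cite{BP} that PPT operations attain $C(p)$ when an error is absent, and the same question for LOCC is left open there. Theorem~\ref{thm2} answers it in the presence of $\cY$, but not for $\cP$ alone. The noise of $\cY$ is used like a precomputed oblivious transfer~\cite{Bea95}.

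Finally, the relative entropy bound also applies to the two-way secret-key capacity~\cite{PLOB}, and an ebit yields a secret bit. So Theorems~\ref{thm1} and~\ref{thm2} remain true with that capacity in place of $Q_2$.

\section{Proof of the Main Results}\label{proofs}
\subsection{Parity checks and the posterior process}
We start with the local operation on which the protocol rests. It adds a parity of the label to the phase error of one further pair.
\begin{lemma}\label{transfer}
Let $\ell$ be a linear functional on $\F^{2N}$. There is a unitary $U$ on $N+1$ qubits with the following property. If Alice applies its complex conjugate $\bar U$ and Bob applies $U$, then for all $s\in\F^{2N}$ and $a\in\F$,
\begin{equation*}
\ket{B_s}\ket{B_{(0,a)}}\longmapsto\ket{B_s}\ket{B_{(0,a+\ell(s))}}.
\end{equation*}
\end{lemma}
\begin{proof}
The commutation form on Pauli strings is non-degenerate. Hence there is a Pauli string $R$ such that $RP_sR^\dagger=(-1)^{\ell(s)}P_s$ for every $s$. Let $U=I\otimes\proj0+R\otimes\proj1$. Then
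\begin{equation*}
U(P_s\otimes Z^a)U^\dagger=P_s\otimes Z^{a+\ell(s)}.
\end{equation*}
The claim follows because $\bar U\otimes U$ fixes $\ket\Phi^{\otimes(N+1)}$.
\end{proof}
Suppose that the last pair is an ebit, and that both parties afterwards measure it in the $X$ basis. Their outcomes agree exactly when $\ell(s)=0$. So one ebit reveals any one parity of the label and leaves $\ket{B_s}$ unchanged. Over many copies, the cost of such a check drops to its entropy.

To state this, define a \emph{parity tree} to be a finite binary decision tree in which every internal node evaluates a linear functional of the label. Let $T=T(s)$ be the leaf reached by $s$. For a leaf $t$ of positive probability, let $\omega_t=\sum_s\PP(s\,|\,T=t)B_s$. The next lemma is the partial breeding principle of \cite{VV,HDD}. We prove it in the appendix.
\begin{lemma}\label{tree}
Let $\omega$ be a Bell-diagonal state with $D(\omega)>0$. For every parity tree,
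\begin{equation*}
D(\omega)\ge\sum_t\PP(T=t)D(\omega_t)-H(T).
\end{equation*}
\end{lemma}
We now construct the test. Take one copy of $\rho$, with label $e$, and four copies of $\sigma_q$. Index these four copies by the vectors $w\in\F^2$, and denote their labels by $(0,a_w)$. The bits $a_w$ are iid Bernoulli($q$) and independent of $e$. The following parity tree $\cG$ outputs a \emph{vote} $V\in\{-1,0,1\}$.
\begin{enumerate}
\item Evaluate $\sum_wa_w$.
\item If this sum is $0$, evaluate all four bits $a_w$ and set $V=0$.
\item If it is $1$, evaluate both coordinates of
\begin{equation*}
o=e+\sum_wa_ww\in\F^2,
\end{equation*}
and then evaluate the single bit $y=a_o$. Set $V=1$ if $y=1$, and $V=-1$ if $y=0$.
\end{enumerate}
Note that the last functional depends on the earlier answer $o$.
\begin{lemma}\label{gadget}
The tree $\cG$ has the following properties.
\begin{enumerate}
\item[(a)] For every leaf $g$ there is an affine map $A_g:\F^2\to\F^4$ such that $g$ is reached if and only if $a=A_g(e)$.
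\item[(b)] For every leaf $g$, with vote $V(g)$, and every $u\ne0$,
\begin{equation*}
\PP(g\,|\,e=u)=\theta^{V(g)}\,\PP(g\,|\,e=0).
\end{equation*}
\item[(c)] Given $e=u\ne0$, the vote is $1$ with probability $4q^3(1-q)$ and $-1$ with probability $4q(1-q)^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
A leaf reached through step 2 fixes $a$ and does not involve $e$. For such a leaf (a) and (b) are immediate.

A word $a$ of odd weight has weight $1$ or $3$, so it can be written uniquely as
\begin{equation}\label{odd}
a_w=\ind[w=r]+m,\qquad r\in\F^2,\quad m\in\F.
\end{equation}
Its probability is $q(1-q)^3$ if $m=0$, and $q^3(1-q)$ if $m=1$. The four vectors of $\F^2$ sum to zero, so $\sum_wa_ww=r$. Therefore
\begin{equation*}
o=e+r,\qquad y=\ind[o=r]+m=\ind[e=0]+m.
\end{equation*}
Thus the leaf $(o,y)$ is reached if and only if $a$ has odd weight, $r=o+e$ and $m=y+\ind[e=0]$. Substituting in \eqref{odd}, we find that this is equivalent to
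\begin{equation*}
a_{o+u}=y+\ind[e=u]+\ind[e=0]\quad\text{for all }u\in\F^2,
\end{equation*}
with addition modulo $2$. For $u=0$ the right side is the constant $y$. For $u\ne0$ it is $y$ plus the indicator of the line $\{0,u\}$, which is an affine function of $e$. This proves (a).

The same description gives the likelihoods. A leaf $(o,1)$ has probability $q(1-q)^3$ if $e=0$, and probability $q^3(1-q)$ for each $e\ne0$. For a leaf $(o,0)$ these two values are exchanged. This proves (b), and summing over the four values of $o$ proves (c).
\end{proof}
Next, take $n$ disjoint groups of four copies of $\sigma_q$. Run $\cG$ on each group in turn, always with the same copy of $\rho$, and let $V_1,\dots,V_n$ be the votes. For $0\le i\le n$, define
\begin{equation*}
L_i=\frac{p}{1-p}\,\theta^{V_1+\dots+V_i},\qquad \phi_i=\frac{L_i}{1+L_i}.
\end{equation*}
Let $\kappa$ be the first $i\le n$ with $L_i\ge1$, and set $\kappa=\infty$ if there is no such $i$.
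\begin{lemma}\label{process}
The following statements hold.
\begin{enumerate}
\item[(a)] Given the answers of the first $i$ rounds, $e=0$ has probability $1-\phi_i$, and $e=u$ has probability $\phi_iv_u$ for each $u\ne0$.
\item[(b)] If $\kappa\le n$, then $C(\phi_\kappa)\le\Delta$.
\item[(c)] $\PP(e\ne0,\ \kappa=\infty)\le\frac12\zeta^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $e$, the rounds are independent. Part (a) therefore follows from Bayes' rule and Lemma~\ref{gadget}(b).

For part (b), note that $L_0<1$ and that each round multiplies $L_i$ by $\theta$, $1$ or $\theta^{-1}$. If $q$ is matched to $p$, then every $L_i$ is an integer power of $\theta$. In this case $L_\kappa=1$ and $C(\phi_\kappa)=0$. In general we have $1\le L_\kappa<\theta^{-1}$, and so
\begin{equation*}
0\le2\phi_\kappa-1\le\frac{1-\theta}{1+\theta}=\frac{1-2q}{q^2+(1-q)^2}\le2(1-2q).
\end{equation*}
The standard inequality $h(x)\ge4x(1-x)$ gives $C(x)\le(2x-1)^2$, which proves (b).

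For part (c) we use the Bhattacharyya bound. Write $\bar q=1-q$. Given $e\ne0$, the votes are iid, and by Lemma~\ref{gadget}(c),
\begin{align*}
\EE[\theta^{-V_1/2}\,|\,e\ne0]
&=1-4q^3\bar q-4q\bar q^3+8q^2\bar q^2\\
&=1-4q\bar q(\bar q-q)^2=\zeta.
\end{align*}
If $\kappa=\infty$, then $L_n<1$. Hence
\begin{align*}
\PP(e\ne0,\ \kappa=\infty)&\le p\,\EE[L_n^{-1/2}\,|\,e\ne0]\\
&=\sqrt{p(1-p)}\,\zeta^n\le\tfrac12\zeta^n.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}
Let $\omega=\rho\otimes\sigma_q^{\otimes k}$. By Remark~\ref{rem} we have $G_k=D(\omega)-kC(q)$.
\subsubsection{Upper bound}
Let $\tau_0=(B_{(0,0)}+B_{(0,1)})/2$. Applying \eqref{general} with the separable state $\tau_v\otimes\tau_0^{\otimes k}$ gives $D(\omega)\le C(p)+kC(q)$.

\subsubsection{Lower bound}
Additional copies of $\sigma_q$ can be distilled separately, so $G_k$ is nonnegative and nondecreasing in $k$. For $k<4$ the claimed bound is negative. It therefore suffices to treat $k=4n$ with $n\ge1$. Note that $D(\omega)\ge kC(q)>0$, so Lemma~\ref{tree} applies.

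Consider the following parity tree. Run $\cG$ on the groups in order, and stop after round $\kappa$ or after round $n$, whichever comes first.
\begin{itemize}
\item If $\kappa\le n$, evaluate every phase bit of the unused groups. We call the resulting leaf a \emph{discard} leaf.
\item If $\kappa=\infty$, evaluate both coordinates of $e$. We call the resulting leaf a \emph{keep} leaf.
\end{itemize}
Let $a\in\F^k$ be the vector of all phase bits. By Lemma~\ref{gadget}(a), at each leaf $a$ is a known affine function of $e$.

We first bound $D(\omega_t)$. At a keep leaf the whole label is known, so $D(\omega_t)=k+1$. At a discard leaf, write $a_i=\ell_i(e)+c_i$, where the linear functional $\ell_i$ and the bit $c_i$ are known. Apply Lemma~\ref{transfer} with the functional $\ell_i$ to the copy of $\rho$ and the $i$-th dephased pair. The label of that pair becomes $(0,c_i)$, whatever the value of $e$, and Bob corrects it by applying $Z^{c_i}$. Doing this for every $i$ and then discarding the copy of $\rho$ leaves exactly $k$ ebits. Consequently,
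\begin{equation}\label{yield}
\sum_t\PP(T=t)D(\omega_t)\ge k+1-\PP(\kappa\le n).
\end{equation}

We next compute $H(T)$. The leaf $T$ is a function of $(e,a)$, and $a$ is a function of $(e,T)$. Thus $H(e,T)=H(e,a)$, that is,
\begin{equation}\label{cost}
H(T)=h(p)+pH(v)+kh(q)-H(e\,|\,T).
\end{equation}
At a keep leaf $e$ is known. At a discard leaf, the bits of the unused groups are independent of $e$ and of the earlier answers. So the law of $e$ at such a leaf is given by Lemma~\ref{process}(a) with $i=\kappa$, and its entropy is $h(\phi_\kappa)+\phi_\kappa H(v)$. Moreover,
\begin{equation*}
\EE\big[\phi_\kappa\ind[\kappa\le n]\big]=\PP(e\ne0,\ \kappa\le n).
\end{equation*}
It follows that
\begin{align}\label{resid}
H(e\,|\,T)&=\EE\big[h(\phi_\kappa)\ind[\kappa\le n]\big]\nonumber\\
&\quad+H(v)\,\PP(e\ne0,\ \kappa\le n).
\end{align}

We now insert \eqref{yield}, \eqref{cost} and \eqref{resid} in Lemma~\ref{tree}. Using $p=\PP(e\ne0)$, we obtain
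\begin{align*}
D(\omega)&\ge kC(q)+C(p)-\EE\big[C(\phi_\kappa)\ind[\kappa\le n]\big]\\
&\quad-H(v)\,\PP(e\ne0,\ \kappa=\infty).
\end{align*}
By Lemma~\ref{process}(b), the expectation is at most $\Delta$. Since $H(v)\le\log3<2$, Lemma~\ref{process}(c) shows that the last subtracted term is at most $\zeta^n$. Hence $G_k\ge C(p)-\Delta-\zeta^n$. \qed

\subsection{Proof of Corollary~\ref{cor}}
By Theorem~\ref{BPthm}, the number $\gamma=C(p)-D(\rho)$ is positive. We have $\Delta<\gamma$ if $q$ is matched to $p$, and also if $4(1-2q)^2<\gamma$. For any such $q$, Theorem~\ref{thm1} provides a $k$ with $G_k>D(\rho)$.

Now split $k$ copies of $\rho\otimes\sigma_q$ into one copy of $\rho\otimes\sigma_q^{\otimes k}$ and $k-1$ copies of $\rho$. Distilling these separately gives
\begin{align*}
kD(\rho\otimes\sigma_q)&\ge D(\rho\otimes\sigma_q^{\otimes k})+(k-1)D(\rho)\\
&=G_k+kD(\sigma_q)+(k-1)D(\rho)\\
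&>kD(\rho)+kD(\sigma_q).
\end{align*}
Together with Remark~\ref{rem}, this proves part (1).

For part (2) we argue as in \cite{SST}. The Choi state of $\mathcal M$ is
\begin{equation*}
\omega=\tfrac12\,\rho\otimes\proj0+\tfrac12\,\sigma_q\otimes\proj1,
\end{equation*}
where Bob holds the flag. Given $M$ copies, he reads and announces the flags. With probability tending to one, the parties then hold $M/2-o(M)$ copies of each of $\rho$ and $\sigma_q$. Thus $D(\omega)\ge\frac12D(\rho\otimes\sigma_q)$, and part (1) gives the strict inequality. Distillation followed by teleportation shows that $Q_2(\mathcal M)\ge D(\omega)$. Attaching a constant flag changes neither $D$ nor $Q_2$, so convexity fails for both. \qed

\subsection{Proof of Theorem~\ref{thm2}}
Let $\eta$ be the Choi state of $\cY$. Its label has entropy $1+h(\lambda)$. Both bounds in \eqref{general}, with $\tau=\tau_0^{\otimes3}$, therefore equal $2-h(\lambda)$. Applying \eqref{general} with $\tau_v\otimes\tau_0^{\otimes3}$ gives
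\begin{equation*}
D(\rho\otimes\eta)\le3-h(p)-h(\lambda).
\end{equation*}
It remains to attain this rate. Since $D(\eta)>0$, Lemma~\ref{tree} applies to $\omega=\rho\otimes\eta$.

Let $\ell$ be the linear functional on $\F^2$ with kernel $\{0,f\}$. As $v_f=0$, we have $\ell(e)=\ind[e\ne0]$ with probability one. We use the parity tree that evaluates $o=\ell(e)+r$ and then $y=a_o$.

The bit $o$ is uniform and independent of $e$. If $e=0$, then $o=r$ and $y$ is Bernoulli($\lambda$). If $e\ne0$, then $o\ne r$ and $y=0$. So $y$ is independent of $o$, and $\PP(y=1)=(1-p)\lambda=1-2p$. This gives
\begin{equation*}
H(T)=1+h(2p).
\end{equation*}

If $y=1$, then $e=0$, $r=o$ and $a_{1-o}=0$. The whole label is known, and $D(\omega_t)=4$.

If $y=0$, then $e\ne0$ with conditional probability $\frac12$. In this case the parties measure their halves of $\rho$ in the eigenbasis of $P_f$ and compare the outcomes. This destroys the pair and reveals $\ell(e)$, and hence $r$. If $\ell(e)=0$, then $a_0=a_1=0$, and the three remaining pairs give three ebits. If $\ell(e)=1$, then the only unknown bit is the Bernoulli($\lambda$) variable $a_{1-o}$, and hashing gives the rate $3-h(\lambda)$. Therefore $D(\omega_t)\ge3-\frac12h(\lambda)$.

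By Lemma~\ref{tree},
\begin{align*}
D(\omega)&\ge4(1-2p)+2p\big(3-\tfrac12h(\lambda)\big)-1-h(2p)\\
&=3-2p-h(2p)-ph(\lambda).
\end{align*}
Computing the entropy of the distribution $(1-2p,p,p)$ in two ways, we find that
\begin{equation*}
h(2p)+2p=h(p)+(1-p)h(\lambda).
\end{equation*}
The lower bound thus equals $3-h(p)-h(\lambda)$, as required. \qed

\section{Appendix}
\subsection{Proof of Lemma~\ref{tree}}
Denote the claimed bound by $R$. We may assume that $R>0$. Fix $\epsilon>0$, and take $M$ copies of $\omega$, with labels $s_1,\dots,s_M$. Below, the constants in $O(\cdot)$ depend only on $\omega$ and on the tree, and $o(1)$ refers to $M\to\infty$. For the moment we let the parties borrow ebits.

For an internal node $u$, let $\ell_u$ be its functional and let $\pi_u$ be the probability that a label passes through $u$. Let $H_u$ be the entropy of $\ell_u(s)$ given that $s$ passes through $u$. By the chain rule,
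\begin{equation*}
\sum_u\pi_uH_u=H(T).
\end{equation*}

The parties process the internal nodes one at a time, each parent before its children. Suppose that they know the set $I_u$ of copies whose labels reach $u$. Given $I_u$, the entries of the vector $y=(\ell_u(s_i))_{i\in I_u}$ are iid with entropy $H_u$. With probability $1-o(1)$ we have $|I_u|\le M(\pi_u+\epsilon)$, and $y$ lies in a known typical set of size at most $2^{M(\pi_uH_u+2\epsilon)}$.

Using public coins, the parties choose $\lceil M(\pi_uH_u+3\epsilon)\rceil$ independent and uniformly random subsets of $I_u$. The parity of $y$ on each subset is a linear functional of the joint label. By Lemma~\ref{transfer}, they can learn it at the cost of one ebit and without changing the label. By the union bound, the probability that another vector of the typical set has the same parities is at most $2^{-\epsilon M}$. So they recover $y$ with probability $1-o(1)$, and with it the sets belonging to the children of $u$.

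After the last node, they have spent $M(H(T)+O(\epsilon))$ ebits, and they know all the leaves $T(s_i)$ with probability $1-o(1)$. Compare this with the ideal procedure in which each decoded vector is replaced by the true one. The final states of the two procedures are within trace distance $o(1)$. In the ideal procedure, the transcript determines the leaves, and it is independent of the labels given the leaves. Conditioned on the transcript, the copies are therefore in the state $\bigotimes_i\omega_{T(s_i)}$.

With probability $1-o(1)$, each leaf $t$ occurs at least $M(\PP(T=t)-\epsilon)$ times. Distilling each class separately yields
\begin{equation*}
M\Big(\sum_t\PP(T=t)D(\omega_t)-O(\epsilon)\Big)
\end{equation*}
ebits. The net gain is $M(R-O(\epsilon))$, which is positive for small $\epsilon$.

It remains to dispense with the borrowed ebits. Since $D(\omega)>0$, they can be distilled from $cM$ further copies of $\omega$, where $c$ is a constant. Run the procedure $J$ times in succession, on fresh copies, and let each run supply the ebits needed by the next. The errors add in trace distance, so for fixed $J$ the total error is $o(1)$. The resulting rate is at least $\frac{J}{J+c}(R-O(\epsilon))$. Letting $J\to\infty$ and then $\epsilon\to0$ proves the lemma. \qed

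\end{document}
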